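\documentclass[aps,prb,twocolumn]{revtex4-2}
\usepackage{amsmath,amssymb,bm}

\newcommand{\bS}{\bm{S}}
\newcommand{\bs}{\bm{s}}
\newcommand{\bphi}{\bm{\varphi}}
\newcommand{\bmm}{\bm{m}}
\newcommand{\bu}{\bm{u}}
\newcommand{\bv}{\bm{v}}
\newcommand{\be}{\bm{e}}
\newcommand{\cH}{{\cal H}}
\newcommand{\cE}{{\cal E}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Tr}{{\rm Tr}\,}
\newcommand{\st}[1]{\langle\!\langle #1\rangle\!\rangle}

\begin{document}

\title{Square-lattice Heisenberg antiferromagnet for $S\ge1$:\\
a rigorous one-loop bound on the correlation length}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that the correlation length of the spin-$S$ Heisenberg
antiferromagnet on the square lattice obeys
$\ln\xi\ge[1-o(1)]\,2\pi Jm_S^2/T$ as $T/JS^2\to0$, uniformly in $S\ge1$,
and that the staggered susceptibility grows with at least twice this
exponent. Here $m_S$ is the ground-state staggered magnetization, and
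$m_S^2\ge S^2-0.71\,S-0.22$. The exponent is three times the one given by
the usual infrared bound. For large spin it is the full exponent
$2\pi\rho_s/T$ predicted by the nonlinear $\sigma$ model and semiclassical
approaches, whatever the ratio $T/JS$. The proof extends Gaussian
domination to nonlinear block spins, which turns the one-loop
renormalization flow into an inequality. No matching upper bound is proved.
\end{abstract}

\maketitle

The subject of this paper is the quantum Heisenberg antiferromagnet (QHAF)
\begin{equation}
 \cH=J\sum_{\langle xy\rangle}\bS_x\cdot\bS_y~,
\label{e.H}
\end{equation}
with $J>0$, $|\bS_x|^2=S(S+1)$, and one term for each bond of the square
lattice. Thermal averages refer to any infinite-volume limit of the Gibbs
states on square tori of even side. We use the reduced temperature
$t=T/JS^2$, the staggered spins $\bs_x=(-1)^{x_1+x_2}\bS_x/S$, and
$G(r)=\langle\bs_0\cdot\bs_r\rangle\ge0$. The correlation length and the
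(equal-time) staggered susceptibility are
\begin{equation}
 \frac1\xi=-\limsup_{r\to\infty}\frac{\ln G(r,0)}{r}~,\quad
 \chi=\frac{S^2}{3}\sum_rG(r)~.
\label{e.def}
\end{equation}

Layered compounds such as K$_2$NiF$_4$ ($S=1$) and Rb$_2$MnF$_4$ ($S=5/2$)
realize this model, and the growth of their correlation length on cooling
has long served as a test of theory. Starting from the nonlinear $\sigma$
model and Polyakov's renormalization flow~\cite{Polyakov}, Chakravarty,
Halperin and Nelson (CHN)~\cite{CHN} predicted
$\ln\xi\simeq2\pi\rho_s/T$, with $\rho_s$ the spin stiffness. Hasenfratz
and Niedermayer (HN)~\cite{HN} computed the prefactor. Cuccoli, Tognetti,
Verrucchi and Vaia~\cite{CTVV} found that the CHN-HN formula misses the data
for $S\ge1$, while a semiclassical approximation, which gives $\xi$ as the
classical correlation length at an effective temperature, accounts for
them. The two descriptions were later reconciled by including cutoff
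effects~\cite{Hasenfratz,BCVV}. Each of them, however, presupposes the
reduction of Eq.~(\ref{e.H}) to an effective theory, and the error of that
reduction is not controlled.

Much less has been proved. The ground state is ordered for
$S\ge1$~\cite{NP,KLS}, and at $T>0$ the correlations decay at least as a
power~\cite{KT}. To our knowledge, the best available lower bound on $\xi$
is the one that follows directly from the infrared bound~\cite{FSS,DLS}.
Each of the three spin components can lose at most $(T/2\pi J)\ln r$ of the
squared magnetization over a distance $r$, and this yields one third of the
expected exponent at large $S$. For classical spins, recent preprints
establish exponential decay at all temperatures~\cite{OAI3,DHY} and the
asymptotics of $\xi$ for four components~\cite{OAI4}. None of their results
is used here.

To state our result we attach a probability measure to each state by means
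of coherent states~\cite{Lieb}. Unit vectors $\bm\Omega_x$ are given a
density proportional to the diagonal element of the density matrix, and
$\bphi_x=(-1)^{x_1+x_2}(1+1/S)\,\bm\Omega_x$. The average $\E$ satisfies
\begin{equation}
 \E\,\varphi_{x_1}^{\alpha_1}\cdots\varphi_{x_d}^{\alpha_d}
 =\langle s_{x_1}^{\alpha_1}\cdots s_{x_d}^{\alpha_d}\rangle
\label{e.cs}
\end{equation}
for distinct sites. It is invariant under spin rotations and, thanks to
time reversal, under all lattice symmetries. In any $T\to0$ limit $\omega$
of thermal states, the averages of $\bphi$ over large squares converge to a
random vector $\bmm_\infty$, by the ergodic theorem. We let $m_S$ be the
largest number such that $S|\bmm_\infty|\ge m_S$ almost surely for every
$\omega$. If $|\bmm_\infty|$ takes a single value, as expected, $m_S$ is the
usual N\'eel order parameter.

We shall prove that \emph{for every $\kappa\in(0,1)$ there is $t_\kappa>0$
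such that, for all $S\ge1$ and $t<t_\kappa$,}
\begin{equation}
 \ln\xi\ge\kappa\,\frac{2\pi Jm_S^2}{T}~,\qquad
 \ln\frac{\chi}{S^2}\ge2\kappa\,\frac{2\pi Jm_S^2}{T}~,
\label{e.main}
\end{equation}
\emph{and that}
\begin{align}
 m_S^2&\ge S(S+1)-1.394\sqrt{\tfrac32S(S+\tfrac14)}\nonumber\\
 &\ge S^2-0.71\,S-0.22>0~.
\label{e.mS}
\end{align}

The idea is to normalize the block spin at each change of scale, as is done
in numerical renormalization schemes~\cite{ST}, and to show that it keeps
obeying an infrared bound whose constant follows the one-loop flow. We first
deal with the ground state. We then derive an exact sum rule for nonlinear
observables, Eq.~(\ref{e.sum}), deduce from it a bound on the fluctuations
inside a block, Eq.~(\ref{e.P}), and iterate this bound. These two relations
are the new ingredients. A loop representation finally leads back from the
block spins to $G$. Until the discussion at the end we set $JS^2=1$.

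Two standard facts are needed~\cite{DLS,KLS}. For real $h_x$ of finite
support let $B=\sum_{\langle xy\rangle}(h_x-h_y)(s^z_x-s^z_y)$ and
$|\nabla h|^2=\sum_{\langle xy\rangle}(h_x-h_y)^2$. Gaussian domination
states that
\begin{equation}
 \Tr e^{-(\cH-B)/t}\le e^{|\nabla h|^2/2t}\,\Tr e^{-\cH/t}~.
\label{e.GD}
\end{equation}
The infrared bound states that the structure factor of $s^z$ obeys, for
$k\ne0$,
\begin{equation}
 {\cal S}(k)\le\frac{t}{4(1-\gamma_k)}
 +\frac1{S^2}\sqrt{\frac{e_S\,(1+\gamma_k)}{6\,(1-\gamma_k)}}~.
\label{e.IR}
\end{equation}
Here $\gamma_k=(\cos k_1+\cos k_2)/2$, and $e_S=S(S+\frac14)$ is an upper
bound on $-\langle\bS_x\cdot\bS_y\rangle$ in any state in which all bonds
are equivalent.

Equation~(\ref{e.mS}) is the known bound of Refs.~\cite{NP,KLS}, but we need
it for each value of $|\bmm_\infty|$ and not just on average (a similar
issue arises for classical spins in Ref.~\cite{BC}). For a local operator
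$A$, Jensen's inequality in the eigenbasis of $\cH$ gives
\[
 \frac{\Tr A^\dagger e^{-(\cH-B)/t}A}{\Tr e^{-\cH/t}}\ge
 \langle A^\dagger A\rangle\,
 e^{-\langle A^\dagger[\cH,A]-A^\dagger BA\rangle/t\langle A^\dagger A\rangle}.
\]
By Eq.~(\ref{e.GD}) the left side is at most
$\|A\|^2e^{|\nabla h|^2/2t}$. Letting $t\to0$ we find
\begin{equation}
 \omega\big(A^\dagger[\cH,A]-A^\dagger BA
 +\tfrac12|\nabla h|^2A^\dagger A\big)\ge0~.
\label{e.gs}
\end{equation}
In particular $\omega(A^\dagger[\cH,A'])$ is a positive form.

Let $W$ be a real polynomial in the squared modulus of the average of $\bs$
over a square of side $L$. Let $\omega_W$ be the $L\to\infty$ limit of
$\omega(W\cdot\,W)/\omega(W^2)$, assuming that the denominator does not tend
to zero. The commutator $[\cH,W]$ stays bounded, and
$\omega(W[\cH,W])=\frac12\omega([W,[\cH,W]])=O(L^{-2})$. On replacing $A$ by
$AW$, the Schwarz inequality for the above form therefore shows that
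Eq.~(\ref{e.gs}) also holds for $\omega_W$. We take $A=1+yB$ and expand to
second order in $h$; the linear terms vanish by rotational invariance.
Minimizing over real $y$ gives
\[
 \omega_W(B^2)^2\le\tfrac14|\nabla h|^2\,\omega_W([B,[\cH,B]])~.
\]
Writing $B=\sum_xb_xs_x^z$, the last factor is at most
$(2e_S/3S^4)\sum_{\langle xy\rangle}(b_x+b_y)^2$. Concentrating $h$ at one
wave vector, we see that the structure factor of $\omega_W$ obeys
Eq.~(\ref{e.IR}) with $t=0$. Its atom at $k=0$, summed over the components,
is $\E[W^2|\bmm_\infty|^2]/\E W^2$, with $W$ evaluated at
$|\bmm_\infty|^2$. Its total weight is $1+1/S$. The zone average of
$\sqrt{(1+\gamma_k)/(1-\gamma_k)}$ is $1.393\ldots$ and $W$ is arbitrary, so
Eq.~(\ref{e.mS}) follows.

We come now to the sum rule. Let
$Z(\bm h)=\Tr\exp(-\cH/t+\sum_x\bm h_x\cdot\bs_x)$. For a polynomial $A$ in
the commuting variables $\varphi_x^\alpha$ we define the static (Duhamel)
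average
\[
 \st{A}=A(\partial/\partial\bm h)\,Z(\bm h)/Z(0)\big|_{\bm h=0}~,
\]
taking the infinite-volume limit along a subsequence. This functional is
invariant under the lattice symmetries and, by H\"older's inequality, has
modulus at most one on monomials. It need not be positive. Let $O$ be a real
polynomial in the variables of one column, $O_r$ its translate to column
$r$, and
\begin{equation}
 \cE(O)=\sum_{d\ge1}\frac{t^d}{d!}\,\st{\nabla^dO_0\cdot\nabla^dO_1}~,
\label{e.E}
\end{equation}
where the dot contracts the site and spin indices of the $d$ derivatives.
We claim that there is a positive measure $\nu$ on $[-1,1]$ such that
\begin{equation}
 \st{O_0O_r}=\!\int\!\lambda^{|r|+1}d\nu~,\quad
 \int\!(1-\lambda^2)\,d\nu=\cE(O)~.
\label{e.sum}
\end{equation}
The same holds for rows. Spectral representations of this kind are a
familiar consequence of reflection positivity~\cite{FILS,ADC}. What matters
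here is that $\cE(O)$ involves only products of derivatives taken at facing
sites, however long and nonlinear $O$ may be.

The proof starts from the Gaussian decoupling of Refs.~\cite{DLS,FILS}. Up
to a constant, $\cH=\frac12\sum_{\langle xy\rangle}(\bs_x-\bs_y)^2$. Since
$-\bS$ is unitarily equivalent to the complex conjugate of $\bS$, the
matrices $\bs_x$ on the two sublattices can be chosen complex conjugate to
each other. We cut the torus in half, one cut running between columns $0$
and $1$. We use the Trotter formula with $P$ slices, keeping a separate
factor for each component $\alpha$ of the cut bonds. Each factor
$\exp[-(s_x^\alpha-s_y^\alpha)^2/2tP]$ is the average of
$\exp[i\zeta(s_x^\alpha-s_y^\alpha)]$ over a Gaussian variable $\zeta$ of
variance $1/tP$. Thus $Z(\bm h)$ is the $P\to\infty$ limit of the scalar
product $(\Phi_{\bm h^-},\Phi_{\bm h^+})$ in the $L^2$ space of the
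$\zeta$'s. Here $\Phi_{\bm h}(\zeta)$ is the trace over the right half,
$\bm h^+$ denotes the sources of that half, and $\bm h^-$ is the mirror
image of the others.

If the sources of column $1$ are placed in the same factors as the
$\zeta$'s, they enter $\Phi$ only through $i\zeta+h/P$. On this column
$\partial/\partial h_x^\alpha$ therefore acts as
\[
 a_x^\alpha=-\frac iP\sum_{\rm slices}\frac{\partial}{\partial\zeta_x^\alpha}~,
 \qquad
 [a_x^\alpha,a_y^{\beta\dagger}]=t\,\delta_{xy}\delta_{\alpha\beta}~.
\]
Put $v_0=O(a^\dagger)\Phi_0$ and, for $j\ge1$,
$v_j=O_j(\partial/\partial\bm h)\Phi_{\bm h}|_{\bm h=0}$. For $i,j\ge1$ the
product $(v_i,v_j)/Z$ tends to $\st{O_{1-i}O_j}$. This is also true for
$i=0$, because $(v_0,v_j)=(\Phi_0,O(a)v_j)$. Finally, normal ordering gives
\[
 O(a)O(a^\dagger)=\sum_{d\ge0}\frac{t^d}{d!}\,
 \nabla^dO(a^\dagger)\cdot\nabla^dO(a)~,
\]
so that $(v_0,v_0)/Z$ tends to $c_0=\st{O_0O_1}+\cE(O)$. With
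$c_r=\st{O_0O_{r-1}}$ for $r\ge1$, the matrix $(c_{i+j})_{i,j\ge0}$ is a
limit of Gram matrices. By Hamburger's theorem the $c_r$ are the moments of
a positive measure, which is supported in $[-1,1]$ since they are bounded.
As $c_0-c_2=\cE(O)$, Eq.~(\ref{e.sum}) is proved.

Two consequences will be used. For odd $\ell$ and real $h_r$,
\begin{equation}
 \st{\big[{\textstyle\sum_r}h_r(O_{\ell(r+1)}-O_{\ell r})\big]^2}
 \le\ell\,\cE(O)\sum_rh_r^2~.
\label{e.grad}
\end{equation}
If moreover $\Lambda\ge10$, $0<p\le\pi$, and $R\ge\Lambda/p$ is an integer,
then
\begin{equation}
 \st{O^2}\le\frac{\ell\,\cE(O)}{4p}+\frac{K^2pR}{4}\,
 \st{\big[{\textstyle\frac1R\sum_{r=1}^R}O_{\ell r}\big]^2}~,
\label{e.int}
\end{equation}
where $K=1+1/\Lambda$. Indeed, the covariance of the columns $\ell r$ is a
superposition of the positive kernels $w^{|r-r'|}$, $w=\lambda^\ell$, with a
weight $\lambda\,d\nu$ that has the sign of $w$. For $w\ge0$ put
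$z=(1-w)/(1+w)$. Then $z\le\ell(1-\lambda)/(1+\lambda)$, and hence
$4\lambda z\le\ell(1-\lambda^2)$. The Fourier transform of the kernel,
multiplied by $2-2\cos k$, is at most $4z$. Since negative $w$ only lower
the left side, Eq.~(\ref{e.grad}) follows.

For Eq.~(\ref{e.int}) let $\phi=R^{-1}\sum_{r,r'=1}^Rw^{|r-r'|}$. When
$0\le w<1$, the inverse of the $R\times R$ matrix $w^{|r-r'|}$ is
tridiagonal and its entries add up to at most $Rz+1$. The Schwarz inequality
gives $\phi\ge1/(z+1/R)$, which also holds at $w=1$. Therefore
\[
 z/p+K^2p\phi/4\ge K-1/pR\ge1~.
\]
When $w<0$ we have $0\le\phi\le1$ and $K^2p/4<1$, so that
$\lambda(1-K^2p\phi/4)\le0$. Integration against $\nu$ completes the proof.

From now on we follow a sequence of systems with $t\to0$, along which $S$
may vary. We fix $\delta>0$ and an integer $M$, choose powers of three
$\ell_0$ and $n$ such that
\[
 \sqrt t\,\ln\ell_0\to1~,\qquad t\ln n\to2\pi\delta~,
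\]
and put $\ell_j=n^j\ell_0$ for $j\le M$. The lattice is tiled by nested
$j$-squares of side $\ell_j$, whose columns and rows we call $j$-segments.
A $0$-observable is a real polynomial in the average $\bmm$ of $\bphi$ over
a $0$-segment. A $(j+1)$-observable is a real polynomial in finitely many
averages $\overline F$ of $j$-observables over the $n$ parts of a
$(j+1)$-segment. The polynomials do not depend on $t$. For $j$-observables
we set
\[
 \Gamma(F,F')=\ell_j\sum_x\nabla_xF\cdot\nabla_xF'~,\quad
 \Gamma(F)=\Gamma(F,F)~.
\]
One has $\Gamma(m^\alpha,m^\beta)=\delta_{\alpha\beta}$ and
$\Gamma(\overline F,\overline{F'})=\overline{\Gamma(F,F')}$. By the chain
rule, $\Gamma(F)$ is again a $j$-observable. Below, $C$ denotes constants
independent of $t$ and $S$, and $\eta$ denotes quantities that vanish faster
than any power of $t$.

On these scales the static average is nearly a probability. Let $A$ be a
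polynomial of bounded degree in averages over $0$-segments, and $\|A\|$ the
sum of the moduli of its coefficients. Then
\begin{equation}
 |\st{A}-\E A|\le\eta\,\|A\|~.
\label{e.cl}
\end{equation}
To see this, let $X$ be the average of $s^\alpha$ over a $0$-segment, $\rho$
the density matrix on a torus, and $U=e^{iyX}$ with $0<y\le1$. At most
$4\ell_0$ bonds touch the segment, and each contributes $O(\ell_0^{-2})$ to
$[X,[X,\cH]]$. Pinsker's inequality thus gives, in trace norm,
\[
 \|\rho-U\rho U^\dagger\|_1^2\le\frac2t\langle U^\dagger\cH U-\cH\rangle
 \le\epsilon^2~,\quad\epsilon^2=\frac{C}{t\ell_0}~.
\]
For positive matrices and $0<u\le1$ the Schatten norms obey
$\|\rho^u-\rho'^u\|_{1/u}\le\|\rho-\rho'\|_1^u$~\cite{BKS}. Expanding $U$ to
first order in $y$ and choosing $y=\epsilon^{u/2}$, we get
$\|[\rho^u,X]\|_{1/u}\le\epsilon^u/y+y=2\epsilon^{u/2}$.

The static average of a monomial of degree $d$ is a mean of traces
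$\Tr\rho^{u_1}X_1\cdots\rho^{u_d}X_d$ with $\sum u_i=1$. We take the factor
with the largest exponent, which is at least $1/d$, and commute it around
the trace, absorbing the other powers of $\rho$ as we go. By H\"older's
inequality each step costs at most $2\epsilon^{1/2d}$. We are left with an
equal-time average, which by Eq.~(\ref{e.cs}) is the classical one up to
$O(1/\ell_0)$. This proves Eq.~(\ref{e.cl}).

We can now evaluate $\cE$. Let $W$ be a $(j+1)$-observable, $F_i$ the values
of a $j$-observable on the $n$ parts of the same segment, and
$O=W\sum_if_iF_i$. Since $\|\nabla_xF\|\le C/\ell_j$ and
$\|\nabla_xW\|\le C/n\ell_j$, we have
$\sum_x\|\nabla_xO\|^2\le C\sum_if_i^2/\ell_j$. Each further derivative
lowers this sum by a factor $C/\ell_0$, because
$\|\nabla_xA\|\le C\|A\|/\ell_0$ and $\sum_x\|\nabla_xA\|\le C\|A\|$. Only
the term $d=1$ of Eq.~(\ref{e.E}) matters, and there Eq.~(\ref{e.cl}) and
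the Schwarz inequality give
\begin{align}
 \ell_j\,\cE(O)\le{}&Kt\;\E\Big[W^2\sum_if_i^2\,\Gamma(F_i)\Big]\nonumber\\
 &+\frac{C\Lambda t}{n}\,\E\Big[\sum_if_iF_i\Big]^2+\eta\sum_if_i^2~.
\label{e.EO}
\end{align}
In the same way, $\cE(F)\le Ct/\ell_j$ for any $j$-observable.

It follows that a $j$-observable takes nearly the same value on all the
$j$-segments $I,I'$ of one $j$-square: uniformly in $I$ and $I'$,
\begin{equation}
 \E\,[F(I)-F(I')]^2\to0~.
\label{e.close}
\end{equation}
For parallel segments, Eq.~(\ref{e.grad}) with $\ell=1$ and
Eq.~(\ref{e.cl}) bound the left side by $Ct$. For perpendicular ones it is
enough to treat the averages of which $F$ is a polynomial. By the parallel
case, each of these may be replaced by its mean over all the columns, or all
the rows, of the square. For $j=0$ the two means coincide. For $j>0$ they
are close by Eq.~(\ref{e.close}) applied in each $(j-1)$-square, and the
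claim follows by induction.

The central estimate is a Poincar\'e inequality that holds in almost every
block. For each $j$-observable $F$ with $j<M$,
\begin{equation}
 \overline{F^2}-\overline F^{\,2}\le\delta\;\overline{\Gamma(F)}+o(1)~,
\label{e.P}
\end{equation}
where $o(1)$ tends to zero in probability. The quantity
$Y=\overline{F^2}-\overline F^{\,2}-\delta\,\overline{\Gamma(F)}$ is a
bounded $(j+1)$-observable. It suffices to show that
$\limsup\E[W^2Y]\le0$ for every $(j+1)$-observable $W$, for we may then take
$W$ to be a polynomial in $Y$ with $W^2$ close to $\max(Y,0)$. We write
$D=\E[W^2\,\overline{\Gamma(F)}]$.

Label the $j$-squares of a $(j+1)$-square by their horizontal and vertical
positions $r,i\in\{0,\dots,n-1\}$. Let $\psi_{ri}$ be the product of $F$,
evaluated on the first column of the square $(r,i)$, and $W$, evaluated on
the $(j+1)$-segment that contains this column. Define $\psi'_{ri}$ in the
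same way with rows. By Eq.~(\ref{e.close}),
$\E(\psi_{ri}-\psi'_{ri})^2\to0$ uniformly. We expand in the orthonormal
modes
\[
 f^q_i=\sqrt{2/n}\,\cos[\pi q(i+\tfrac12)/n]~,\qquad1\le q<n~.
\]
For each $r$, $O^q=\sum_if^q_i\psi_{ri}$ is a column observable, and
$n^{-1}\sum_q(O^q)^2=W^2(\overline{F^2}-\overline F^{\,2})$.

We apply Eq.~(\ref{e.int}) to $O^q$ with $\ell=\ell_j$ and
$p_q=\pi\max(q,\Lambda)/n$. For $R_q$ we take the power of three such that
$\Lambda\le p_qR_q<3\Lambda$; it divides $n$. Averaging over the windows of
$R_q$ consecutive values of $r$ that tile the square, and summing over $q$,
we obtain
\begin{equation}
 \st{W^2(\overline{F^2}-\overline F^{\,2})}\le
 \sum_q\frac{\ell_j\,\cE(O^q)}{4\pi q}+\st{Q(\psi)}~,
\label{e.two}
\end{equation}
where
\[
 Q(\psi)=\frac{K^2}{4n}\sum_qp_qR_q\;
 \mathop{\rm mean}_{\rm windows}
 \Big[\frac1{R_q}\sum_{r\in{\rm window}}\sum_if_i^q\psi_{ri}\Big]^2.
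\]
The sum in Eq.~(\ref{e.two}) is estimated by Eq.~(\ref{e.EO}). We have
\[
 \sum_q\frac{(f_i^q)^2}{q}\le\frac1n\Big(\ln n+C+
 \Big|\ln\sin\frac{\pi(2i+1)}{2n}\Big|\Big)~,
\]
and the last term has a bounded mean over $i$. The second line of
Eq.~(\ref{e.EO}) contributes $O(t)$ by Parseval's identity. The sum is
therefore at most $KD\,t\ln n/4\pi+o(1)$, that is, $KD\delta/2+o(1)$.

In the last term of Eq.~(\ref{e.two}) we pass from columns to rows. The
quadratic form $Q$ is nonnegative and, again by Parseval, at most
$C\Lambda n^{-2}\sum_{ri}\psi_{ri}^2$. Hence
$\E Q(\psi)\le K\,\E Q(\psi')+o(1)$. There are $O(\ln n)$ ranges of $q$ with
constant $R_q$, and on each of them $p_qR_q$ is monotone and bounded.
Summation by parts in $q$ then bounds the sum of the moduli of the
coefficients of $Q$ by $C\Lambda(\ln n)^2=O(t^{-2})$. By Eq.~(\ref{e.cl})
the two kinds of average can be interchanged, and
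\[
 \st{Q(\psi)}\le K\st{Q(\psi')}+o(1)~.
\]

For fixed $i$, the mean $O'$ of $\psi'_{ri}$ over a window is a row
observable. By Eq.~(\ref{e.EO}), the mean of $\ell_j\cE(O')$ over the
windows is at most $(KDt+\eta)/R_q+C\Lambda t/n$. Moreover
$f_i^q=h_{i+1}-h_i$, with
\[
 h_i=\sqrt{\frac2n}\,\frac{\sin(\pi qi/n)}{2\sin(\pi q/2n)}~,\quad
 \sum_ih_i^2=\frac1{4\sin^2(\pi q/2n)}~,
\]
and $h_0=h_n=0$. Summing by parts in $i$ and using Eq.~(\ref{e.grad}) for
rows, we find
\[
 \st{Q(\psi')}\le\frac{K^2}{n}\sum_q
 \frac{p_q\,(KDt+\eta+C\Lambda tR_q/n)}{16\sin^2(\pi q/2n)}~.
\]
Here $n^{-1}\sum_qp_q/[16\sin^2(\pi q/2n)]=\ln n/4\pi+O(\Lambda)$. The term
with $R_q/n\le\Lambda/q$ contributes $O(t)$. The right side is thus
$K^3D\delta/2+o(1)$. Altogether $\E[W^2Y]\le(K^4-1)D\delta+o(1)$, and
Eq.~(\ref{e.P}) follows on letting $\Lambda\to\infty$.

Equation~(\ref{e.P}) remains true for observables built from smooth
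functions instead of polynomials. All arguments range over fixed compact
sets, so $C^1$ approximation of these functions approximates both $F$ and
$\Gamma(F)$, uniformly in $t$.

We are ready to prove Eq.~(\ref{e.main}). If it were false, it would fail
along a sequence with $t\to0$. We may assume either that $S$ is constant and
the states converge to some $\omega$, or that $S\to\infty$. Put
$\mu=\lim m_S/S$, which is positive by Eq.~(\ref{e.mS}). In both cases the
average over a $0$-segment satisfies
\begin{equation}
 |\bmm|\ge\mu-o(1)
\label{e.start}
\end{equation}
in probability. For constant $S$, compare $\bmm$ with the average over an
adjacent square of fixed side $\ell$. Their Fourier multipliers differ by at
most $\min(2,C\ell_0|k|)$, and both tend to zero almost everywhere as
$\ell_0,\ell\to\infty$. By Eq.~(\ref{e.IR}), the mean square difference is
at most $Ct\ln\ell_0$ plus a term that vanishes in this limit. Since
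$t\ln\ell_0\to0$, Eq.~(\ref{e.start}) follows from the definition of $m_S$.
For $S\to\infty$ we have $\mu=1$. Equation~(\ref{e.IR}) then gives
$\E|\bmm|^2\ge1-C(t\ln\ell_0+1/S)$, while $|\bmm|\le1+1/S$.

Let ${\cal N}$ be a smooth, bounded, rotation-covariant map that equals
$\bv/|\bv|$ for $|\bv|\ge\min(\mu,1)/2$. The block spins are
\[
 \bu_0={\cal N}(\bmm)~,\qquad\bu_{j+1}={\cal N}(\overline{\bu_j})~,
\]
and $\Gamma_j$ denotes the matrix $\Gamma(u_j^\alpha,u_j^\beta)$. We show by
induction that
\begin{equation}
 |\bu_j|=1~,\qquad\Gamma_j\le g_j\,(1-\bu_j\bu_j^{T})~,
\label{e.ind}
\end{equation}
for suitable constants $g_j$. These relations and the next ones hold up to
terms that vanish in probability. Such terms are bounded, so they remain
negligible after averaging over the parts of a segment. By
Eq.~(\ref{e.start}) we can take $g_0=1/\mu^2$.

Assume Eq.~(\ref{e.ind}), and that $\tau=g_j\delta\le1/10$. Let
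$\bv=\overline{\bu_j}$ and $\Sigma=\overline{\bu_j\bu_j^T}-\bv\bv^T$, so
that $\sigma=\Tr\Sigma=1-|\bv|^2$. Averaging Eq.~(\ref{e.ind}) gives
$\overline{\Gamma_j}\le g_j(1-\bv\bv^T-\Sigma)$. Equation~(\ref{e.P}),
applied to $\be\cdot\bu_j$ for $\be$ in an arbitrarily fine finite set of
directions, gives $\Sigma\le\delta\,\overline{\Gamma_j}$. Hence
\begin{equation}
 (1+\tau)\,\Sigma\le\tau\,(1-\bv\bv^T)~.
\label{e.Sig}
\end{equation}
The trace of this inequality is $\sigma\le2\tau$. Thus $|\bv|^2\ge4/5$ and
$\bu_{j+1}=\bv/|\bv|$. By the chain rule
$\Gamma_{j+1}=\Pi\,\overline{\Gamma_j}\,\Pi/|\bv|^2$, where $\Pi$ projects
orthogonally to $\bv$. For a unit vector $\be\perp\bv$ we get
\[
 \be\cdot\Gamma_{j+1}\be\le g_j\,\frac{1-\be\cdot\Sigma\be}{1-\sigma}
 =g_j\Big(1+\frac{\sigma-\be\cdot\Sigma\be}{1-\sigma}\Big)~.
\]
The last numerator is the sum of the diagonal elements of $\Sigma$ along
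$\bv$ and along $\bv\times\be$. By Eq.~(\ref{e.Sig}) it is at most
$\tau(\sigma+1)/(1+\tau)$. For $\tau\le1/10$ the bracket is then at most
$1+\tau+4\tau^2$, and Eq.~(\ref{e.ind}) holds at the next level with
\begin{equation}
 \frac1{g_{j+1}}=\frac1{g_j}-\delta\,(1+4g_j\delta)~.
\label{e.flow}
\end{equation}
As $\delta\to0$ this is Polyakov's one-loop flow~\cite{Polyakov}. Only one
of the three spin components drives it. The longitudinal fluctuations are of
higher order, and those along $\be$ cancel between the projection and the
normalization. This is the origin of the factor of three gained over the
usual argument.

Take $\kappa<\kappa'<1$ and $\delta=\kappa'\mu^2/M$. As long as
$1/g_j\ge(1-\kappa')\mu^2/2$, we have $g_j\delta\le2/[(1-\kappa')M]$. For
large $M$ this is below $1/10$, and $M$ steps of Eq.~(\ref{e.flow}) lower
$1/g$ by at most $(1+\kappa')\mu^2/2$. The induction therefore reaches
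$j=M$. We conclude that $\bu_M$ is a unit vector with probability tending to
one, on a scale such that
\begin{equation}
 t\ln\ell_M\to2\pi\kappa'\mu^2~.
\label{e.LM}
\end{equation}

It remains to transfer this order to the spins themselves, for which we use
the loop representation~\cite{AN,Nachtergaele}. Write each spin as the
symmetrized sum of $2S$ spins $1/2$. The exchange between two of these is
$1/4$ minus the singlet projector, which in our basis is
$\frac12\sum_{ab}|aa\rangle\langle bb|$. Expanding the Boltzmann factor in
these projectors, and the symmetrizers in permutations, gives a positive
measure on configurations of closed loops. Each loop carries the normalized
trace of the Pauli matrices inserted along it, because reversing its
direction on the second sublattice undoes the complex conjugation there. In
particular, for $x\ne y$, $G(x-y)/3$ is the probability that two randomly
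chosen constituents at $x$ and $y$ lie on the same loop.

Let $X$ and $X'$ be products of spin components on distinct sites $x_k$ and
$y_l$, with $X$ odd under the rotation by $\pi$ about the first spin axis.
If no loop joins the two sets of insertions, the product of the traces
containing $X$ is both odd and invariant under this rotation, and so it
vanishes. Otherwise the product of all traces has modulus at most one. Hence
\begin{equation}
 |\langle XX'\rangle|\le\frac13\sum_{k,l}G(x_k-y_l)~.
\label{e.loop}
\end{equation}

Since $\E(u_M^z)^2\to1/3$, there is a polynomial $M$-observable $F$, odd
under the above rotation, with $\E F^2\ge1/4$ for small $t$. By its
recursive definition, $F$ is a fixed linear combination of odd monomials in
$\bphi$, each averaged over random sites. Every one of these sites is
uniformly distributed on the $M$-segment $I$, and two of them coincide with
probability $O(1/\ell_0)$. The sites of the two factors of $F^2$ are
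independent. Equations~(\ref{e.cs}) and (\ref{e.loop}) thus give a constant
$c_*>0$ such that, for small $t$,
\begin{equation}
 \ell_M^{-2}\sum_{x\ne y\in I}G(x-y)\ge c_*~.
\label{e.order}
\end{equation}

By equal-time reflection positivity~\cite{FILS},
$G(r,0)=\int\lambda^{r-1}d\nu_G$ for $r\ge1$, with a positive measure of
mass $G(1,0)\le2$. The odd values of $r$ show that its support lies in
$|\lambda|\le e^{-1/\xi}$. The left side of Eq.~(\ref{e.order}) is then at
most $4(1+\xi)/\ell_M$, whence $\xi\ge c_*\ell_M/4-1$. Next, the plain
average of $\bphi$ over $I$ is an $M$-observable. By Eq.~(\ref{e.close}),
its mean square is asymptotically that of the average over the whole
$M$-square. Since $G\ge0$, this gives $\sum_rG(r)\ge c_*\ell_M^2/2$. In view
of Eq.~(\ref{e.LM}) and of $\kappa'>\kappa$, both inequalities
(\ref{e.main}) hold far along the sequence. This contradiction completes the
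proof.

Let us compare the result with the CHN-HN formula
\begin{equation}
 \xi\simeq\frac e8\,\frac{c}{2\pi\rho_s}\,e^{2\pi\rho_s/T}
 \Big(1-\frac{T}{4\pi\rho_s}\Big)~,
\label{e.CHN}
\end{equation}
where $c$ is the spin-wave velocity. Equation~(\ref{e.main}) has $Jm_S^2$ in
place of $\rho_s$. With the spin-wave estimates $m_S\simeq S-0.197$ and
$\rho_s\simeq JS(S-0.118)$~\cite{HZO}, the ratio of the two is about $0.73$
for $S=1$ and $0.89$ for $S=5/2$. Without any such estimate,
Eqs.~(\ref{e.main}) and (\ref{e.mS}) give
\[
 \liminf_{S\to\infty,\;t\to0}t\ln\xi\ge2\pi~,
\]
however the two limits are taken. This covers both the renormalized
classical regime $T\ll JS$ and the classical regime $JS\ll T\ll JS^2$. In
this limit the exponent shared by Eq.~(\ref{e.CHN}), by its cutoff-corrected
version~\cite{Hasenfratz}, and by the semiclassical
theory~\cite{CTVV,BCVV} is therefore a true lower bound, and none of them
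can overestimate $\xi$ by more than a factor $e^{o(1/t)}$. On the other
hand, at fixed small $t$ the prefactor of Eq.~(\ref{e.CHN}) vanishes as
$1/S$, whereas our bound stays large. Equation~(\ref{e.CHN}) cannot hold
uniformly in $S$, in line with the conclusions of
Refs.~\cite{CTVV,Hasenfratz}.

The argument has definite limits. It gives no upper bound on $\xi$ and no
prefactor, and at fixed $S$ it does not reach $\rho_s$. The threshold
$t_\kappa$ is not explicit, so Eq.~(\ref{e.main}) says nothing about any
particular measured temperature.

As for $S=1/2$, the restriction $S\ge1$ was essential only in
Eq.~(\ref{e.mS}). The same proof gives Eq.~(\ref{e.main}) for $S=1/2$,
provided that $m_{1/2}$, as defined above, is positive. N\'eel order in this
case has recently been established by Chadha et al.~\cite{Chadha}. To remove
the proviso it is enough that their lower bound apply uniformly to the
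symmetric ground states $\omega_W$.

\end{document}
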